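# Partial regularity and holes for Wasserstein barycenters and multi-marginal optimal transport

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $W_2$-barycenter of finitely many positive $C^{k,\alpha}$ densities has a positive $C^{k,\alpha}$ density on an open set of full mass, and that the optimal maps are $C^{k+1,\alpha}$ diffeomorphisms there. This holds on every complete Riemannian manifold. It also holds for $W_p$, $1<p<\infty$, away from the boundaries of the fixed-point sets. The proof rests on an $\varepsilon$-regularity theorem for general multi-marginal costs, which extends the partial regularity theorem of De Philippis and Figalli to any number of marginals. We also show that full regularity is false. Barycenters of three smooth positive densities on a disc can have holes and discontinuous optimal maps, for an open set of data. In higher dimensions this happens even for uniform measures on smooth convex bodies.

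## 1. Introduction

Let $\lambda_i>0$ and $\sum_{i=1}^N\lambda_i=1$. A $W_p$-barycenter of $\mu_1,\dots,\mu_N$ is a minimizer $\nu$ of $\sum_i\lambda_iW_p^p(\mu_i,\nu)$. For $p=2$ and $\mu_i=f_i\,dx$ on $\mathbb R^d$, its density $\rho$ solves, in a weak sense, an obstacle problem for a system of Monge–Ampère equations [AC]:
$$f_i(\nabla\varphi_i)\det D^2\varphi_i=\rho,\qquad \sum_i\lambda_i\varphi_i\le\tfrac12|z|^2\ \text{ with equality on }\operatorname{spt}\nu .$$
We ask whether smooth data give a smooth barycenter and smooth optimal maps.

### Previous results

For $N\ge3$ the existing theory is measure-theoretic.

- Gangbo and Święch [GS] proved that the quadratic multi-marginal problem is solved by a measurable map. Kim and Pass [KP1] gave a general condition for this. For the dimension of optimal plans see [Pa, BF].
- Agueh and Carlier [AC] proved an $L^\infty$ bound for $\rho$. Absolute continuity was proved on compact manifolds by Kim and Pass [KP2], and for all $1<p<\infty$ by Brizzi, Friesecke and Ried [BFR].
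- Brizzi and Portinale [BP] proved $L^q$ bounds for $p\ne2$ under conditions on the supports.
- Higher regularity is known after adding an entropic penalty, which removes the free boundary [CEK].

To my knowledge, for $N\ge3$ and $d\ge2$ it was not known in general that $\rho$ is continuous near even one point of its support.

For two marginals, Caffarelli [Ca] proved full regularity for the quadratic cost on convex domains. Partial regularity is due to Figalli and Kim [FK] and, for general costs, to De Philippis and Figalli [DF]. Variational proofs were given in [GO, OPR]. They were extended to $p$-costs away from fixed points in [GK], and to the two-marginal Coulomb cost in [FR].

### New results

Fix $k\in\{0,1,\dots,\infty\}$ and $\alpha\in(0,1)$. We say that a probability measure $\mu$ is *of class $C^{k,\alpha}$ on $\Omega$* if $\Omega$ is open, $\mu(\Omega)=1$, and $\mu$ has a positive $C^{k,\alpha}_{\rm loc}$ density on $\Omega$. Nothing is assumed about the shape of $\Omega$.

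Let $\mathcal M$ be a complete connected smooth Riemannian manifold without boundary, for example $\mathbb R^d$, and let $1<p<\infty$. Let $\mu_i\in\mathcal P_p(\mathcal M)$ be of class $C^{k,\alpha}$ on $\Omega_i$. We check in Section 4 that the barycenter $\nu$ is unique, and that there are continuous maps $T_i:\operatorname{spt}\nu\to\mathcal M$ transporting $\nu$ optimally to $\mu_i$. Put $F_i=\{z\in\operatorname{spt}\nu:T_i(z)=z\}$ and
$$F=\emptyset\ \text{ if }p=2,\qquad F=\textstyle\bigcup_i\partial F_i\ \text{ if }p\ne2 .$$

**Theorem A.** *There is an open set $\mathcal R\subset\operatorname{spt}\nu$ with $\nu(\mathcal R\cup F)=1$ such that:*

1. *$\nu$ has a positive $C^{k,\alpha}_{\rm loc}$ density on $\mathcal R$;*
2. *each $T_i$ is a $C^{k+1,\alpha}_{\rm loc}$ diffeomorphism of $\mathcal R$ onto an open subset of $\Omega_i$.*

So for $p=2$ the class $C^{k,\alpha}$ is preserved by barycenters, the free boundary $\partial\operatorname{spt}\nu$ carries no mass, and $\Omega_i\setminus T_i(\mathcal R)$ is a relatively closed null set.

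For $p\ne2$ we make no claim on the closed nowhere dense set $F$. Fixed points are also excluded in the two-marginal result [GK]. In $\mathbb R^d$, the set $F$ is empty if each $\operatorname{spt}\mu_i$ misses the convex hull of the other supports.

Next we consider general costs. Let $\Omega_i\subset\mathbb R^d$ be bounded open sets, and let $c$ be $C^{k+2,\alpha}$ near $\prod\overline\Omega_i$. We use two conditions.

**(T)** Whenever $\sum_ju_j(x_j)\le c(x)$ on $\prod\overline\Omega_j$, each map $x\mapsto(x_i,D_ic(x))$ is injective on the set where equality holds.

**(ND)** For $x\in\prod\Omega_i$, every positive semidefinite matrix with off-diagonal blocks $D^2_{ij}c(x)$ has kernel of dimension at most $d$.

Condition (T) is the twist on splitting sets of [KP1], imposed in each variable. Condition (ND) follows from Pass's non-degeneracy condition (MMA2) in [Pa]; see Section 3. For $N=2$ they are the usual twist and non-degeneracy conditions.

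**Theorem B.** *Assume (T) and (ND), and let $\mu_i$ be of class $C^{k,\alpha}$ on $\Omega_i$. Then there are open sets $U_i\subset\Omega_i$ of full Lebesgue measure in $\Omega_i$, and $C^{k+1,\alpha}_{\rm loc}$ diffeomorphisms $\tau_i:U_1\to U_i$, such that $(\mathrm{id},\tau_2,\dots,\tau_N)_\#\mu_1$ is the unique minimizer of $\int c\,d\gamma$ with marginals $\mu_i$.*

The singular sets cannot be removed, even under the hypotheses of Caffarelli's theorem. Here $B_r$ is the open ball of radius $r$ centered at $0$.

**Theorem C.** *Let $p=2$ and $\mathcal M=\mathbb R^d$, and fix any weights.*

*(a) Let $d\ge2$ and $N\ge3$. There are $R,\eta>0$ and centrally symmetric probability measures $\mu_i^\circ$ supported in $B_R$ with the following property. If $W_2(\mu_i,\mu_i^\circ)<\eta$ for all $i$, then every barycenter satisfies $\nu(B_{1/2})=0$. If moreover $\mu_1$ has a density that is positive on $B_R$, then there is a set $D\subset B_R$ with $\mathcal H^{d-1}(D)>0$ such that no representative of the Brenier map from $\mu_1$ to $\nu$ is continuous at any point of $D$.*

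*(b) Let $d\ge9$ and $N=3$, or $d\ge4$ and $N=d^2$. There are smooth, uniformly convex, centrally symmetric bodies whose uniform measures $\mu_i$ have a barycenter with $\nu(B_{1/2})=0$. None of the Brenier maps from $\mu_i$ to $\nu$ has a representative that is continuous at $0$.*

Part (a) applies to a nonempty open set of smooth positive densities on $\overline B_R$, and to suitable Gaussian mixtures. The Brenier map from $\mu_1$ to $\nu$ equals $\sum_i\lambda_i\tau_i$, where $\tau$ is the Gangbo–Święch map. So $\tau$ is discontinuous as well.

### Method and credits

The main new ingredient is a Caccioppoli inequality for the Kantorovich potentials (Lemma 2.3). It follows by evaluating the dual constraint on the diagonal, and needs neither a comparison principle nor a competitor. The problem then linearizes to a strongly elliptic system of $N-1$ equations.

The combination of a Caccioppoli inequality with blow-up follows Evans [Ev]. The affine Campanato iteration follows [GO, OPR], and the use of Alexandrov's theorem follows [DF]. Smooth counterexamples are obtained from singular ones by approximation, as in [Ca, Lo]. A phenomenon related to Theorem C, the failure of maximal monotonicity for multi-conjugate convex functions, was found by Lim [Li].

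## 2. The $\varepsilon$-regularity theorem

Write $\mathbf B_r=(B_r)^N$ and $\hat z=(z,\dots,z)$, and let $\Delta=\{\hat z:z\in\mathbb R^d\}$. For $x\in(\mathbb R^d)^N$ put
$$x'=x-\hat x_1=(0,x_2-x_1,\dots,x_N-x_1).$$
In this section, constants depend only on $d,N,\alpha,\Lambda$ unless indicated, and are taken nondecreasing in $\Lambda\ge1$.

**Definition.** A *$\Lambda$-configuration* consists of the following data.

- **(C1)** A cost $c\in C^{2,\alpha}(\mathbf B_4)$ with $Dc(0)=0$, such that $Q=D^2c(0)$ satisfies $\Lambda^{-1}|x'|^2\le Qx\cdot x\le\Lambda|x'|^2$.
- **(C2)** Locally Lipschitz functions $u_i$ on $B_4$ with $\sum_iu_i(x_i)\le c(x)$ on $\mathbf B_4$.
- **(C3)** A finite measure $\gamma$ on $\mathbf B_4$ such that $\sum_iu_i(x_i)=c(x)$ and $|x'|\le\frac12$ on $\operatorname{spt}\gamma$.
- **(C4)** Functions $f_i\in C^{0,\alpha}(B_3)$ with $\Lambda^{-1}\le f_i\le\Lambda$, such that the $i$-th marginal of $\gamma$ equals $f_i\,dx$ on $B_3$.

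Its *excess* and *data error* are
$$e=\Big(\int|x'|^2d\gamma\Big)^{1/2},\qquad \delta=[D^2c]_{\alpha,\mathbf B_4}+\sum_i[f_i]_{\alpha,B_3}.$$

Since $\ker Q=\Delta$, we have $Qx=Qx'$ and $\sum_i(Qx)_i=0$. Also, if $x\in\operatorname{spt}\gamma$ has one coordinate in $B_2$, then $x\in\mathbf B_3$.

**Theorem 2.1.** *There is $\varepsilon_0=\varepsilon_0(d,N,\alpha,\Lambda)>0$ with the following property. For every $\Lambda$-configuration with $e+\delta\le\varepsilon_0$ there is a map $\tau=(\mathrm{id},\tau_2,\dots,\tau_N)$ on $B_1$ such that*
$$\gamma|_{\{x_1\in B_1\}}=\tau_\#(f_1\,dx|_{B_1}),\qquad\|\tau_i-\mathrm{id}\|_{C^{1,\alpha}(B_1)}\le C(e+\delta).$$
*Each $\tau_i$ is a diffeomorphism onto its image, and $u_i$ is $C^2$ on that image. If $c\in C^{k+2,\alpha}$ and $f_i\in C^{k,\alpha}$, then $\tau\in C^{k+1,\alpha}_{\rm loc}(B_{1/2})$.*

### Basic estimates

Put $\omega=\sum_i\operatorname{osc}_{B_3}u_i$.

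**Lemma 2.2.** *In a $\Lambda$-configuration,*
$$|x'|^2\le4\Lambda\sum_{i\ge2}\big[u_i(x_i)-u_i(x_1)\big]+C\delta^2\quad\text{on }\operatorname{spt}\gamma,\tag{2.1}$$
$$\nabla u_i(x_i)=D_ic(x)=(Qx')_i+O(\delta)\quad\text{for $\gamma$-a.e. $x$ with }x_i\in B_3.\tag{2.2}$$
*If $s=e+\delta\le1$, then*
$$\|\nabla u_i\|_{L^2(B_3)}\le Cs,\qquad\omega\le Cs^{\frac2{d+2}},\qquad|x'|\le Cs^{\frac1{d+2}}\ \text{ on }\operatorname{spt}\gamma\cap\mathbf B_3.\tag{2.3}$$

*Proof.* On $\mathbf B_4$ we have $|Dc(x)-Qx|\le C\delta$. Hence
$$c(x)-c(\hat x_1)\ge\tfrac12Qx\cdot x-C\delta|x'|\ge\tfrac1{4\Lambda}|x'|^2-C\delta^2 .$$
On $\operatorname{spt}\gamma$ we have $c(x)=\sum_iu_i(x_i)$, while $c(\hat x_1)\ge\sum_iu_i(x_1)$. This gives (2.1).

Points of $\operatorname{spt}\gamma$ minimize $c-\sum_iu_i$. So (2.2) follows from Rademacher's theorem and (C4).

By (2.2) and (C4), $\|\nabla u_i\|_{L^2(B_3)}\le Cs$ and $\|\nabla u_i\|_{L^\infty(B_3)}\le C$. Let $v$ be $u_i$ minus its mean on $B_3$. The Lipschitz bound gives $|v|\ge\frac12\|v\|_\infty$ on a set of measure at least $C^{-1}\|v\|_\infty^d$. By Poincaré's inequality, $\|v\|_\infty^{d+2}\le C\|v\|_{L^2}^2\le Cs^2$. This bounds $\omega$, and (2.1) gives the last claim. ∎

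**Lemma 2.3 (Caccioppoli inequality).** *In a $\Lambda$-configuration,*
$$\int_{\mathbf B_1}|x'|^2d\gamma\le C\Big(\sum_i\inf_{a\in\mathbb R}\|u_i-a\|^2_{L^2(B_3)}+\delta^2+\omega e^2\Big).$$

*Proof.* Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Let $v_i=u_i-a_i$, with $a_i$ chosen so that $\int\chi^2v_i\,dx=0$. Then $\|v_i\|_{L^2(B_3)}\le C\inf_a\|u_i-a\|_{L^2(B_3)}$, and $|v_i|\le\omega$ on $B_3$.

Put $I=\int\chi^2(x_1)|x'|^2d\gamma$. By (2.1),
$$I\le C\delta^2+4\Lambda\sum_{i\ge2}\int\chi^2(x_1)\big[v_i(x_i)-v_i(x_1)\big]d\gamma .$$
By (C4), the $i$-th integral equals
$$\int\chi^2v_i\,(f_i-f_1)\,dx+\int\big[\chi^2(x_1)-\chi^2(x_i)\big]v_i(x_i)\,d\gamma .$$
The first term is at most $C\delta\|v_i\|_{L^2(B_3)}$, because $f_i-f_1$ is within $C\delta$ of a constant.

The second integrand vanishes outside $\mathbf B_3$, and
$$|\chi^2(x_1)-\chi^2(x_i)|\le C\chi(x_1)|x'|+C|x'|^2.$$
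So the second term is at most $CI^{1/2}\|v_i\|_{L^2(B_3)}+C\omega e^2$. Young's inequality concludes the proof. ∎

### Changes of frame

A *frame* is a triple $(\xi,M,r)$, where $\xi\in\mathbf B_1$, $0<r\le\frac18$, and $M=(M_1,\dots,M_N)$ consists of symmetric $d\times d$ matrices with $\sum_iM_i=0$. Suppose that $t=|\xi'|+|M|+\delta$ is small, and put
$$H=D^2c(\xi)-\operatorname{diag}(M_i)=Q-\operatorname{diag}(M_i)+O(\delta).$$

The form $H$ is positive definite on $\{x_1=0\}$. Hence $Hx\cdot x$ has a unique minimizer $Lz=(L_1z,\dots,L_Nz)$ on $\{x_1=z\}$. It is linear in $z$, with $L_1=I$ and $|L_i-I|\le Ct$. Write the minimum value as $Jz\cdot z$, with $J$ symmetric. Then $H-\operatorname{diag}(J,0,\dots,0)$ is positive semidefinite and annihilates the range of $L$.

Since $Q\hat z=0$ and $|Lz-\hat z|\le Ct|z|$,
$$Jz\cdot z=(H-Q)\hat z\cdot\hat z+O(t^2)|z|^2 .$$
As $\sum_iM_i=0$, it follows that
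$$|J|\le C(\delta+t^2).\tag{2.4}$$

Let $M_1^+=M_1+J$, and $M_i^+=M_i$ for $i\ge2$. Define
$$q_i(x_i)=D_ic(\xi)\cdot(x_i-\xi_i)+\tfrac12M_i^+(x_i-\xi_i)\cdot(x_i-\xi_i),\qquad\Phi_i(y_i)=\xi_i+rL_iy_i .$$
With $\Phi=\prod_i\Phi_i$, set
$$\begin{aligned}\tilde c&=r^{-2}\Big(c-\sum_iq_i\Big)\circ\Phi,&\tilde u_i&=r^{-2}(u_i-q_i)\circ\Phi_i,\\ \tilde\gamma&=r^{-d}\big((\Phi^{-1})_\#\gamma\big)\big|_{\mathbf B_4},&\tilde f_i&=|\det L_i|\,f_i\circ\Phi_i.\end{aligned}\tag{2.5}$$

**Lemma 2.4.** *If $e+t$ is small, depending on $\Lambda$ and $r$, then (2.5) is a $(\Lambda+Ct)$-configuration, and*
$$\tilde\delta\le(1+Ct)r^\alpha\delta,\qquad\tilde e\le C_r(e+t).$$
*Only $C_r$ depends on $r$.*

*Proof.* We have $\Phi_i(B_4)\subset B_2$ and $D\tilde c(0)=0$. The matrix $D^2\tilde c(0)$ annihilates $\Delta$ and is within $Ct$ of $Q$. This gives (C1). Condition (C2), the equality in (C3), and the bounds on $\tilde f_i$ and $\tilde\delta$ are immediate.

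For $x\in\mathbf B_4$ and $y=\Phi^{-1}(x)$ we have $|y'|\le r^{-1}(|x'|+Ct)$. Since $\gamma(\mathbf B_2)\le C$, this bounds $\tilde e$.

Now let $x\in\operatorname{spt}\gamma$, and suppose that some $y_i$ lies in $B_4$. Then $x\in\mathbf B_3$, so $|y'|\le\frac12$ by (2.3). This completes (C3). It also shows that $y_i\in B_3$ implies $y\in\mathbf B_4$. So the restriction in (2.5) removes no mass over $B_3$, and (C4) holds. ∎

### Decay of the excess

Put $\beta=(1+\alpha)/2$.

**Lemma 2.5.** *There are $\theta\in(0,\frac1{32}]$ and $\varepsilon_1,C_0,C_1>0$ with the following property. Every $\Lambda$-configuration with $e+\delta\le\varepsilon_1$ has a frame $(\xi,M,\theta)$, to which Lemma 2.4 applies, such that*
$$\xi_1=0,\qquad|\xi|+|M|\le C_0e,\qquad\tilde e\le\theta^\beta e+C_1\delta .$$

*Proof.* The constants $C_0$ and $\theta$ are specified below, in terms of $d,N,\alpha,\Lambda$ only. Suppose that the claim fails for $\varepsilon_1=1/n$ and $C_1=n$, for every $n$. We index the counterexamples by $n$ and pass to subsequences freely.

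The frame $(0,0,\theta)$ gives $n\delta_n<C_\theta(e_n+\delta_n)$. Hence $e_n>0$ for large $n$, and
$$e_n\to0,\qquad\delta_n/e_n\to0.$$

*Step 1: the limit system.* We may assume that $Q_n\to Q$. Let $w_i^n$ be $u_i^n/e_n$ minus its mean on $B_3$. By (2.3), $w_i^n\to w_i$ weakly in $H^1(B_3)$ and strongly in $L^2(B_3)$, with $\|w_i\|_{H^1}\le C$.

Let $j^n=(0,j_2^n,\dots,j_N^n)$ be the Lebesgue density on $B_3$ of the first marginal of the vector measure $e_n^{-1}x'\,\gamma_n$. By Jensen's inequality, $\|j^n\|^2_{L^2(B_3)}\le\Lambda$. So we may assume that $j^n\rightharpoonup j$ in $L^2(B_3)$.

Let $\zeta\in C_c^\infty(B_2)$. Taylor's formula gives
$$\int\zeta\,\frac{f_i^n-f_1^n}{e_n}\,dx=\frac1{e_n}\int\big[\zeta(x_i)-\zeta(x_1)\big]d\gamma_n=\int\nabla\zeta\cdot j_i^n\,dx+O(e_n).$$
The oscillation of $(f_i^n-f_1^n)/e_n$ tends to zero. Taking one $\zeta$ with $\int\zeta=1$, we see that these functions are bounded, so we may assume that they converge uniformly to constants $m_i$. We may then assume that all the $f_i^n$ converge uniformly to the same constant $\kappa\in[\Lambda^{-1},\Lambda]$. In the limit,
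$$-\operatorname{div}j_i=m_i\quad\text{in }B_2 .$$

Next, (2.2) gives
$$\int\zeta\,\nabla w_i^n\,f_i^n\,dx=\frac1{e_n}\int\zeta(x_i)D_ic_n(x)\,d\gamma_n=\int\zeta\,(Q_nj^n)_i\,dx+O\Big(e_n+\frac{\delta_n}{e_n}\Big).$$
Hence $\kappa\nabla w_i=(Qj)_i$ in $B_2$. In particular $\sum_i\nabla w_i=0$.

Let $(A_{il})_{i,l\ge2}$ be the inverse of the positive definite block matrix $(Q_{il})_{i,l\ge2}$. Since $j_1=0$, we obtain $j_i=\kappa\sum_{l\ge2}A_{il}\nabla w_l$ for $i\ge2$. Therefore
$$-\operatorname{div}\sum_{l\ge2}A_{il}\nabla w_l=m_i/\kappa\quad\text{in }B_2,\qquad i=2,\dots,N.$$
This is a strongly elliptic system with constant coefficients, and the derivatives of $w$ solve the homogeneous system. Interior estimates show that $w$ and $j$ are smooth in $B_2$, with $\|\nabla w\|_{C^2(B_1)}\le C$.

*Step 2: the frame.* Set
$$\xi^n=e_n\,j(0)/\kappa,\qquad M_i^n=e_nD^2w_i(0).$$
Then $\xi_1^n=0$, $\sum_iM_i^n=0$ and $|\xi^n|+|M^n|\le C_0e_n$. This defines $C_0$.

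We have $D_ic_n(\xi^n)/e_n\to\nabla w_i(0)$, and $J_n/e_n\to0$ by (2.4). So $q_i^n/e_n$ converges uniformly on $B_3$ to the second-order Taylor polynomial of $w_i-w_i(0)$ at $0$.

Apply the frame $(\xi^n,M^n,r)$ with $r=4\theta$. For large $n$ it gives a $2\Lambda$-configuration with
$$\tilde\delta_n=o(e_n),\qquad\tilde e_n\le C_\theta e_n,\qquad\tilde\omega_n\to0,$$
where the last claim uses (2.3). The strong $L^2$ convergence of $w_i^n$ gives
$$\limsup_n\,e_n^{-2}\inf_a\|\tilde u_i^n-a\|^2_{L^2(B_3)}\le Cr^{-d-4}\int_{B_{4r}}|z|^6dz\le C\theta^2 .$$
By Lemma 2.3, $\int_{\mathbf B_1}|y'|^2d\tilde\gamma_n\le(C\theta^2+o(1))e_n^2$.

The squared excess for the frame $(\xi^n,M^n,\theta)$ is exactly $4^{d+2}$ times this integral. So that excess is at most $(C_2\theta+o(1))e_n$, with $C_2$ independent of $\theta$. If $\theta$ is chosen with $C_2\theta\le\frac12\theta^\beta$, we reach a contradiction. ∎

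### Proof of Theorem 2.1

*The $C^{1,\alpha}$ estimate.* Put $s=e+\delta$ and fix $z\in B_1$. The frame $(\hat z,0,\frac18)$ gives a $(\Lambda+1)$-configuration with $e_0+\delta_0\le Cs$.

Apply Lemma 2.5 repeatedly, with the constants that belong to $\Lambda+2$. We obtain $\Lambda_n$-configurations which, with $s_n=e_n+\delta_n$, satisfy
$$e_{n+1}\le\theta^\beta e_n+C_1\delta_n,\qquad\delta_{n+1}\le(1+C_3s_n)\theta^\alpha\delta_n,\qquad\Lambda_{n+1}\le\Lambda_n+C_3s_n .$$
Suppose inductively that $C_3\sum_{l<n}s_l\le\frac12$. Then $\Lambda_l\le\Lambda+2$ and $\delta_l\le2\theta^{l\alpha}\delta_0$ for $l\le n$. Since $\beta>\alpha$, it follows that $s_l\le C\theta^{l\alpha}s$ for $l\le n$, with $C$ independent of $n$. If $\varepsilon_0$ is small, then $s_n\le\varepsilon_1$ and $C_3\sum_{l\le n}s_l\le\frac12$. So the iteration continues indefinitely.

Let $r_n=\theta^n/8$. The composed change of variables has the form
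$$x_1=z+r_ny_1,\qquad x_i=b_i^n+r_nL_i^ny_i,\qquad|L_i^n|\le C.$$
Thus $x_i-\ell_i^n(x_1)=r_nL_i^n(y_i-y_1)$ for suitable affine maps $\ell_i^n$. By (C4) for the $n$-th configuration, no mass with $x_1\in B_{r_n}(z)$ has been discarded. Therefore
$$\int_{\{x_1\in B_{r_n}(z)\}}|x-\ell^n(x_1)|^2d\gamma\le Cr_n^{d+2}e_n^2\le Cs^2r_n^{d+2+2\alpha}.$$

Let $\tau(x_1)$ and $V(x_1)$ be the conditional mean and variance of $x$ given $x_1$. For all $z\in B_1$ and $r\le\frac18$ we get
$$\inf_{\ell\text{ affine}}\int_{B_r(z)}\big(V+|\tau-\ell|^2\big)\,dx\le Cs^2r^{d+2+2\alpha}.$$
Lebesgue differentiation gives $V=0$ a.e. in $B_1$, so $\gamma$ is induced by $\tau$ there. Also $\|\tau_i-\mathrm{id}\|_{L^2(B_1)}\le Cs$. Campanato's characterization of $C^{1,\alpha}$ now gives the stated estimate.

For small $\varepsilon_0$, each $\tau_i$ is therefore a diffeomorphism onto its image. By (2.2), $\nabla u_i\circ\tau_i=D_ic\circ\tau$ a.e., so $u_i$ is $C^2$ on $\tau_i(B_1)$.

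*Higher regularity.* Let $k\ge1$. Differentiating the last identity gives
$$(D\tau_i)^T\sum_jD^2_{ij}c(\tau)D\tau_j=(D\tau_i)^TD^2u_i(\tau_i)D\tau_i,$$
which is a symmetric matrix. By (2.3), all the mass with $x_i\in\tau_i(B_{1/2})$ has $x_1\in B_1$. Hence on $B_{1/2}$, for $i\ge2$,
$$f_i(\tau_i)\det D\tau_i-f_1=0,\qquad\operatorname{skew}\Big[(D\tau_i)^T\sum_jD^2_{ij}c(\tau)D\tau_j\Big]=0 .$$

Write this system for $(\tau_2,\dots,\tau_N)$ as $\mathcal F(z,\tau,D\tau)=0$. The function $\mathcal F$ is $C^{k,\alpha}$, and polynomial in its last argument. When that argument is within $Cs$ of $(I,\dots,I)$, the derivative of $\mathcal F$ with respect to it is within $Cs$ of the linear map
$$\mathcal A_0Y=\Big(f_i(0)\operatorname{tr}Y_i,\ \operatorname{skew}\sum_{j\ge2}Q_{ij}Y_j\Big)_{i\ge2}.$$

Suppose that $\mathcal A_0(v\otimes\zeta)=0$, where $v=(0,v_2,\dots,v_N)$ and $0\ne\zeta\in\mathbb R^d$. Then $v_i\perp\zeta$ and $(Qv)_i\parallel\zeta$ for $i\ge2$. So $Qv\cdot v=0$, and $v=0$. By compactness, $|\mathcal A_0(v\otimes\zeta)|\ge C^{-1}|v||\zeta|$.

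Any difference quotient $w$ of $(\tau_2,\dots,\tau_N)$ satisfies an equation $\mathcal A(z)Dw=g$. Here $\mathcal A$, $g$ and $w$ are locally bounded in $C^{0,\alpha}$, uniformly in the increment, and $|\mathcal A-\mathcal A_0|\le Cs$. Hence
$$\operatorname{div}(\mathcal A_0^T\mathcal A\,Dw)=\operatorname{div}(\mathcal A_0^Tg).$$
For small $\varepsilon_0$, independent of $k$, this system satisfies the Legendre–Hadamard condition.

For such systems, $C^{m,\alpha}$ coefficients and data give interior $C^{m+1,\alpha}$ estimates [GM, Ch. 5]. The case $m=0$ gives $\tau\in C^{2,\alpha}_{\rm loc}$. If $\tau\in C^{m+1,\alpha}_{\rm loc}$ with $1\le m<k$, then its first derivatives solve such a system with $\mathcal A,g\in C^{m,\alpha}_{\rm loc}$. So $\tau\in C^{m+2,\alpha}_{\rm loc}$, and we conclude by induction. ∎

## 3. Almost every point is regular

Let $\gamma$ be a probability measure on a product of $N$ smooth $d$-dimensional manifolds, with marginals $\mu_i$. Suppose that $\sum_iu_i(x_i)\le c(x)$ everywhere, with equality on a set $\Gamma\supset\operatorname{spt}\gamma$. We call $x^\circ\in\Gamma$ *good* if the following hold for all $i$, in local coordinates.

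- **(G1)** $c$ is $C^{k+2,\alpha}$ near $x^\circ$, and $\mu_i$ has a positive $C^{k,\alpha}$ density near $x_i^\circ$.
- **(G2)** $u_i$ is Lipschitz near $x_i^\circ$ and has a second-order Taylor expansion at $x_i^\circ$.
- **(G3)** If $x^n\in\Gamma$ and $x_i^n\to x_i^\circ$, then $x^n\to x^\circ$.
- **(G4)** The kernel $\mathcal K_{x^\circ}$ of $H=D^2c(x^\circ)-\operatorname{diag}(D^2u_j(x_j^\circ))$ has dimension at most $d$.

**Proposition 3.1.** *For $\gamma$-a.e. good point $x^\circ$ there are an open neighborhood $U$ of $x_1^\circ$ and a map $\tau=(\mathrm{id},\tau_2,\dots,\tau_N):U\to\Gamma$ such that:*

1. *$\gamma|_{\{x_1\in U\}}=\tau_\#(\mu_1|_U)$;*
2. *each $\tau_i$ is a $C^{k+1,\alpha}$ diffeomorphism onto an open set, on which $u_i$ is $C^2$;*
3. *$\tau(x_1^\circ)=x^\circ$, and the range of $D\tau(x_1^\circ)$ is $\mathcal K_{x^\circ}$.*

*Proof.* At a good point, the nonnegative function $c-\sum_iu_i$ has the expansion
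$$\tfrac12H(x-x^\circ)\cdot(x-x^\circ)+o(|x-x^\circ|^2).$$
Hence $H\ge0$, and
$$\operatorname{dist}(x-x^\circ,\mathcal K_{x^\circ})=o(|x-x^\circ|)\quad\text{as }\Gamma\ni x\to x^\circ.\tag{3.1}$$

*Step 1: the kernel is a.e. a graph over every factor.* Work in one of countably many product charts, with coordinate projections $\pi_i$. Let $Z$ be the set of good points $x$ with $\pi_i(\mathcal K_x)\ne\mathbb R^d$.

Fix a countable dense family of orthogonal projections of rank $d$. By (3.1) and (G4), for each $x\in Z$ there are a projection $P$ in this family and $n\in\mathbb N$ such that $|y-x|\le2|P(y-x)|$ for all $y\in\Gamma$ with $|y-x|<1/n$. So $Z$ is a countable union of sets $g(A)$, with $A\subset\mathbb R^d$ and $g:\mathbb R^d\to\mathbb R^{Nd}$ Lipschitz.

At a.e. $a\in A$, the map $g$ is differentiable and $A$ has outer density one. At such a point, (3.1) shows that the range of $Dg(a)$ lies in $\mathcal K_{g(a)}$. Hence $\det D(\pi_i\circ g)(a)=0$. By the area formula, $\pi_i(Z)$ is Lebesgue null. By (G1) it is $\mu_i$-null, so $Z$ is $\gamma$-null.

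Thus at a.e. good point,
$$\mathcal K_{x^\circ}=\{(L_1z,\dots,L_Nz):z\in\mathbb R^d\},$$
with $L_1=I$ and all $L_i$ invertible.

*Step 2: blow-up.* At such a point put $\Phi_i(y_i)=x_i^\circ+rL_iy_i$, and let $q_i$ be the second-order Taylor polynomial of $u_i$ at $x_i^\circ$. Define rescaled data by (2.5).

Then $D\tilde c(0)=0$. The matrix $D^2\tilde c(0)$ is positive semidefinite, has kernel $\Delta$, and does not depend on $r$. So for small $r$, conditions (C1), (C2) and the bounds on $\tilde f_i$ hold with a fixed $\Lambda$, and $\tilde\delta=O(r^\alpha)$.

Consider points $x\in\Gamma$ with $x_i\in\Phi_i(B_4)$ for some $i$. By (G3), they tend to $x^\circ$ uniformly as $r\to0$. For $y=\Phi^{-1}(x)$, (3.1) gives $|y'|\le o(1)|y|$. Since $|y|\le C(|y_i|+|y'|)$, it follows that $|y'|\to0$ uniformly.

This proves (C3) and (C4) for small $r$, and shows that $\tilde e\to0$. Theorem 2.1 gives the first two assertions. The third follows from (G3) and (3.1). ∎

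**Proof of Theorem B.** By Kantorovich duality [Ke] and successive conjugation, there are optimal potentials on the sets $\overline\Omega_i$ with
$$u_i(x_i)=\min_{(x_j)_{j\ne i}}\Big[c(x)-\sum_{j\ne i}u_j(x_j)\Big].$$
They are continuous, and locally semiconcave in $\Omega_i$. The compact set $\Gamma=\{\sum_iu_i=c\}$ supports every optimal plan.

Suppose that $u_i$ is differentiable at $a\in\Omega_i$. Every $x\in\Gamma$ with $x_i=a$ satisfies $D_ic(x)=\nabla u_i(a)$. By (T) there is only one such $x$. This gives uniqueness of the optimal plan and, by compactness, (G3) almost everywhere. Alexandrov's theorem gives (G2) almost everywhere. Since $H\ge0$, (ND) gives (G4).

So almost every point is good. Let $U_1$ be the union of the neighborhoods from Proposition 3.1, chosen so that $\tau_i(U)\subset\Omega_i$. By the uniqueness just proved, the local maps agree on overlaps and each $\tau_i$ is injective. Put $U_i=\tau_i(U_1)$. Then $\mu_i(U_i)=1$, so $\Omega_i\setminus U_i$ is null. ∎

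**Remark.** For a partition of the indices into two sets, write $v=v_++v_-$ accordingly, and consider the quadratic form $v\mapsto D^2c\,v_+\cdot v_-$. Condition (MMA2) of [Pa] says that some convex combination of these forms has $(N-1)d$ positive eigenvalues and $d$ negative ones. If $H$ is as in (ND) and $Hv=0$, then
$$D^2c\,v_+\cdot v_-=Hv_+\cdot v_-=-Hv_+\cdot v_+\le0.$$
So (MMA2) implies (ND).

## 4. Proof of Theorem A

Put $c_i(x_i,z)=\lambda_i\operatorname{dist}(x_i,z)^p$ and $c(x)=\min_z\sum_ic_i(x_i,z)$.

By the standard gluing argument [CE, BFR], barycenters are exactly the $z$-marginals of the measures $\hat\gamma$ on $\mathcal M^N\times\mathcal M$ that minimize $\int\sum_ic_i(x_i,z)\,d\hat\gamma$ subject to having $x_i$-marginals $\mu_i$. For such a minimizer:

- the $x$-marginal $\gamma$ is optimal for $c$;
- the $(x_i,z)$-marginals are optimal plans;
- $z$ minimizes $\sum_ic_i(x_i,\cdot)$ almost everywhere.

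We use three standard facts of Riemannian geometry.

- **(R1)** If $z=\exp_xv$ and $|v|=\operatorname{dist}(x,z)$, then $-p|v|^{p-2}v$ is a supergradient of $\operatorname{dist}(\cdot,z)^p$ at $x$. It is read as $0$ if $v=0$.
- **(R2)** The function $\operatorname{dist}(\cdot,z)^2$ is locally semiconcave, locally uniformly in $z$. So is $\operatorname{dist}(\cdot,z)^p$ away from the diagonal.
- **(R3)** If the symmetric second difference quotients of $\operatorname{dist}(\cdot,z)^2$ at $x$ are bounded below, then $x$ is not in the cut locus of $z$ [CMS, Prop. 2.5].

**Step 1: potentials.** This step holds for arbitrary $\mu_i\in\mathcal P_p(\mathcal M)$.

The cost $c$ is continuous, nonnegative, and bounded by a sum of $\mu_i$-integrable functions. By [Ke, Thm. 2.21] there are functions $u_i:\mathcal M\to[-\infty,\infty)$ in $L^1(\mu_i)$ such that $\sum_iu_i\le c$, with equality a.e. for every optimal plan. Put
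$$\psi_i(z)=\inf_x\,[c_i(x,z)-u_i(x)].$$
Then $\psi_i<\infty$ and $\sum_i\psi_i\ge0$, so all the $\psi_i$ are finite.

Replace $u_i$ by $\inf_z[c_i(\cdot,z)-\psi_i(z)]$. This increases $u_i$, leaves $\psi_i$ unchanged, and preserves $\sum_iu_i\le c$. The new $u_i$ are upper semicontinuous. Hence
$$\hat\Gamma=\Big\{(x,z):\sum_i\big[c_i(x_i,z)-u_i(x_i)\big]=0\Big\}$$
is closed and supports every minimizer $\hat\gamma$. Its projection $\Gamma=\{\sum_iu_i=c\}$ is also closed. On $\hat\Gamma$,
$$u_i(x_i)+\psi_i(z)=c_i(x_i,z)\ \text{ for all }i,\qquad\sum_i\psi_i(z)=0.\tag{4.1}$$

**Step 2: localization.** Suppose that $v=\inf_z[c_i(\cdot,z)-w(z)]$ is finite on a dense subset of an open set $O$. We claim that $c_i(x,z)-w(z)\to\infty$ as $z\to\infty$, locally uniformly for $x\in O$.

Let $B_{2r}(a)\subset O$. Choose a finite set $Y$, on which $v$ is finite, that comes within $r/4$ of every point of $\overline B_r(a)$. Let $x\in B_{r/4}(a)$ and $z\notin B_r(a)$, and put $\ell=\operatorname{dist}(x,z)$. Following a minimizing geodesic from $a$ to $z$, we find $y\in Y$ with $\operatorname{dist}(y,z)\le\ell-r/2$. Since $-w(z)\ge v(y)-c_i(y,z)$,
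$$c_i(x,z)-w(z)\ge\min_Yv+\lambda_i\big[\ell^p-(\ell-r/2)^p\big].$$
This proves the claim, because $p>1$.

Consequently $\psi_i$ is locally Lipschitz on $\mathcal M$, and $u_i$ is locally Lipschitz on $\Omega_i$. On these sets, the minimizers in their defining formulas are locally bounded.

**Step 3: the maps.** Suppose that $u_i$ is differentiable at $x_i\in\Omega_i$. By (R1), the gradient $\nabla u_i(x_i)$ determines the minimizer $z$ in the formula for $u_i(x_i)$. By compactness, the minimizers for nearby points converge to $z$.

Conversely, $z$ determines $x$ on $\hat\Gamma$. Indeed, let $(x,z),(y,z)\in\hat\Gamma$. By (4.1), replacing $x_j$ by $y_j$ in $(x,z)$ gives another point of $\hat\Gamma$. At any point of $\hat\Gamma$, the point $z$ minimizes $\sum_ic_i(x_i,\cdot)$, so the supergradients at $z$ given by (R1) sum to zero. Hence the supergradients belonging to $x_j$ and $y_j$ agree, and $x_j=y_j$.

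So $\hat\Gamma=\{(T(z),z):z\in\mathcal Z\}$ for some map $T$. By Step 2, the set $\mathcal Z$ is closed and $T$ is continuous. Since $x_1$ determines $(x,z)$ for $\mu_1$-a.e. $x_1$, both $\hat\gamma$ and $\nu$ are unique. Also, (G3) holds at every $x^\circ\in\Gamma\cap\prod\Omega_i$ at which all the $u_i$ are differentiable.

**Step 4: avoiding the cut locus.** For $\hat\gamma$-a.e. $(x^\circ,z^\circ)$, each $x_i^\circ$ lies in $\Omega_i$ and $u_i$ is differentiable there. Consider an index $i$ such that $p=2$ or $x_i^\circ\ne z^\circ$.

By Step 3 and (R2), $u_i$ is semiconcave near $x_i^\circ$. Apply Alexandrov's theorem on the open set where $u_i$ is locally semiconcave. After discarding a $\hat\gamma$-null set, $u_i$ has a second-order expansion at $x_i^\circ$.

The function $c_i(\cdot,z^\circ)-\psi_i(z^\circ)$ touches $u_i$ from above at $x_i^\circ$. So its second difference quotients there are bounded below, and the same holds for $\operatorname{dist}(\cdot,z^\circ)^2$. By (R3), $c_i$ is smooth near $(x_i^\circ,z^\circ)$.

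Moreover, $C_i=D^2_{xz}c_i(x_i^\circ,z^\circ)$ is invertible. Indeed, $D_xc_i=-p\lambda_i|v|^{p-2}v$ with $v=\exp_x^{-1}z$, and this is a local diffeomorphism in $z$.

**Step 5: the case $p=2$ or $z^\circ\notin\bigcup_iF_i$.** Here Step 4 applies to every index.

The function $\sum_i[c_i(x_i,z)-u_i(x_i)]$ has a minimum at $(x^\circ,z^\circ)$, so its Hessian there is positive semidefinite. Let $W=\sum_iD^2_{zz}c_i$ be its $zz$-block. If $Wv=0$, then semidefiniteness forces $C_1v=0$, and so $v=0$. Thus $W>0$.

By Step 3, $z^\circ$ is the only minimizer of $\sum_ic_i(x_i^\circ,\cdot)$. By compactness and the implicit function theorem, for $x$ near $x^\circ$ there is a unique minimizer $b(x)$, and $b$ and $c$ are smooth. This gives (G1). At $x^\circ$,
$$Db\,v=-W^{-1}\sum_jC_j^Tv_j,\qquad(Hv)_i=G_iv_i+C_i\,Db\,v,\qquad G_i:=D^2_{xx}c_i-D^2u_i .$$
The diagonal blocks of $H$ are positive semidefinite, so $G_i\ge C_iW^{-1}C_i^T>0$. Hence $Hv=0$ implies $v_i=-G_i^{-1}C_i\,Db\,v$. So $Db$ is injective on $\ker H$, which proves (G4).

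Proposition 3.1 therefore applies at almost every such point. The map $S=b\circ\tau$ has an invertible differential at $x_1^\circ$, because the range of $D\tau(x_1^\circ)$ is $\ker H$. After shrinking $U$, the map $S$ is a $C^{k+1,\alpha}$ diffeomorphism onto a neighborhood $V$ of $z^\circ$.

Since $(\tau(y),S(y))\in\hat\Gamma$ for $y\in U$, we have $T=\tau\circ S^{-1}$ on $V$. It follows that $\nu|_V=S_\#(\mu_1|_U)$, which has a positive $C^{k,\alpha}$ density.

**Step 6: the case $p\ne2$ and $z^\circ\in\operatorname{int}F_i\setminus F$.** Let $A\subset\operatorname{int}F_i$ be a Borel set. By Step 3, the events $\{z\in A\}$ and $\{x_i\in A\}$ agree $\hat\gamma$-a.e. So $\nu=\mu_i$ on $\operatorname{int}F_i$, and $\nu$ has a positive $C^{k,\alpha}$ density near $z^\circ=x_i^\circ\in\Omega_i$.

Fix $j$. If $z^\circ\in\operatorname{int}F_j$, then $T_j=\mathrm{id}$ near $z^\circ$. By (R1), $\nabla u_j=0$ a.e. there, so $u_j$ is constant near $z^\circ$.

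Otherwise $z^\circ\notin F_j$. We apply Proposition 3.1 with two marginals, to the $(z,x_j)$-marginal of $\hat\gamma$, the cost $c_j$, the potentials $(\psi_j,u_j)$ and the graph of $T_j$. Near $z^\circ$, the infimum defining $\psi_j(z)$ is attained at $T_j(z)$, which is close to $x_j^\circ$. So $\psi_j$ is semiconcave near $z^\circ$. Together with Steps 3 and 4, this gives (G1)–(G3) at almost every such point. Condition (G4) holds because $C_j$ is invertible. Thus $T_j$ is a $C^{k+1,\alpha}$ diffeomorphism near almost every such $z^\circ$.

**Conclusion.** Let $\mathcal R$ be the set of points that have a neighborhood with the following two properties:

- $\nu$ has a positive $C^{k,\alpha}$ density on it;
- each $T_i$ maps it by a $C^{k+1,\alpha}$ diffeomorphism onto an open subset of $\Omega_i$ on which $u_i$ is differentiable.

This set is open, and Steps 5 and 6 give $\nu(\mathcal R\cup F)=1$. By Step 3, each $T_i$ is injective on $\mathcal R$. ∎

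## 5. Proof of Theorem C

### A model whose barycenter lies on a sphere

We need orthogonal projections $P_i$ onto proper nonzero subspaces $E_i\subset\mathbb R^d$, numbers $a_i>0$, and even polynomials $g_i$ on $E_i$, such that
$$\sum_ia_iP_i=I,\qquad\sum_ig_i(P_iz)=(|z|^2-1)^2.\tag{5.1}$$
We use three families.

1. For $d=2$ and $N=3$, take three lines at equal angles. Then $\sum_iP_i=\frac32I$ and $\sum_i|P_iz|^4=\frac98|z|^4$.
2. For $d\ge3$ and $N=3$, split $z=(z^1,z^2,z^3)$ into three orthogonal blocks, and let $P_i$ delete the $i$-th block. Then $\sum_iP_i=2I$, and each term in the expansion of $(|z^1|^2+|z^2|^2+|z^3|^2-1)^2$ omits a block.
3. For $N=d^2$, take the lines spanned by the basis vectors $\mathbf e_j$ and by $\mathbf e_j\pm\mathbf e_l$, $j<l$. Then $\sum_iP_i=dI$ and
$$6|z|^4=\sum_{j<l}\big[(z_j+z_l)^4+(z_j-z_l)^4\big]-(2d-8)\sum_jz_j^4 .$$

In each case (5.1) can be satisfied. To increase $N$, repeat a projection, split its coefficient $a_i$, and take $g_i=0$ for the new copies.

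For $0<\varepsilon\le1$ define
$$\varphi_i^\circ(z)=\lambda_i^{-1}\Big[\frac{a_i}2|P_iz|^2-\varepsilon g_i(P_iz)\Big].$$
By (5.1),
$$\sum_i\lambda_i\varphi_i^\circ(z)=\tfrac12|z|^2-\varepsilon(|z|^2-1)^2.\tag{5.2}$$
Choose $R>1$, independent of $\varepsilon$, such that $|\nabla\varphi_i^\circ|\le R-1$ on $\overline B_1$. Then fix $\varepsilon$ so small that $\varphi_i^\circ$ is uniformly convex on $E_i\cap\overline B_R$. In particular it is convex on $\overline B_R$.

Let $\sigma$ be the uniform probability measure on the unit sphere, and put
$$\mu_i^\circ=(\nabla\varphi_i^\circ)_\#\sigma,\qquad\gamma^\circ=(\nabla\varphi_1^\circ,\dots,\nabla\varphi_N^\circ)_\#\sigma .$$
Write $\bar x=\sum_i\lambda_ix_i$. By (5.2), $\sum_i\lambda_i\nabla\varphi_i^\circ(z)=z$ on the sphere.

The plan $\gamma^\circ$ maximizes $\int|\bar x|^2d\gamma$ among plans with marginals $\mu_i^\circ$. To see this, let $v_i(x_i)=\max_{|z|\le R}[x_i\cdot z-\varphi_i^\circ(z)]$. Taking $z=\bar x$ gives $\sum_i\lambda_iv_i(x_i)\ge\frac12|\bar x|^2$ on $(B_R)^N$. By convexity, equality holds on $\operatorname{spt}\gamma^\circ$.

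### Stability of the hole

For arbitrary marginals in $\mathcal P_2(\mathbb R^d)$, take $\psi_i$ from Step 1 of Section 4 and put $\varphi_i=\frac12|z|^2-\psi_i/(2\lambda_i)$. These are finite convex functions with $\sum_i\lambda_i\varphi_i\le\frac12|z|^2$. By (4.1), every $x$ in the support of an optimal plan satisfies
$$x_i\in\partial\varphi_i(\bar x)\ \text{ for all }i,\qquad\sum_i\lambda_i\varphi_i(\bar x)=\tfrac12|\bar x|^2.\tag{5.3}$$
Barycenters are the laws of $\bar x$ under optimal plans. These properties are unchanged if we add to the $\varphi_i$ constants $b_i$ with $\sum_i\lambda_ib_i=0$.

**Lemma 5.1.** *Let $\mu_i^n\to\mu_i^\circ$ in $W_2$, with potentials $\varphi_i^n$. After adding such constants and passing to a subsequence, $\varphi_i^n\to\varphi_i^\circ$ uniformly on $\overline B_1$.*

*Proof.* Along a subsequence, optimal plans $\gamma^n$ converge weakly to a plan $\gamma^\infty$ with marginals $\mu_i^\circ$. Choose a bounded sequence $x^n\in\operatorname{spt}\gamma^n$, and normalize so that $\varphi_i^n(\bar x^n)=\frac12|\bar x^n|^2$.

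By (5.3), the $\varphi_i^n$ are locally uniformly bounded below. The inequality for their sum then bounds them above. So a subsequence converges locally uniformly to convex functions $\varphi_i^\infty$. These satisfy $\sum_i\lambda_i\varphi_i^\infty\le\frac12|z|^2$, and (5.3) holds for them on $\operatorname{spt}\gamma^\infty$.

Their Legendre transforms satisfy
$$\sum_i\lambda_i(\varphi_i^\infty)^*(x_i)\ge|\bar x|^2-\sum_i\lambda_i\varphi_i^\infty(\bar x)\ge\tfrac12|\bar x|^2,$$
with equality throughout exactly when (5.3) holds. By the optimality of $\gamma^\circ$,
$$\int\sum_i\lambda_i(\varphi_i^\infty)^*(x_i)\,d\gamma^\circ=\int\tfrac12|\bar x|^2d\gamma^\infty\le\int\tfrac12|\bar x|^2d\gamma^\circ .$$
So (5.3) holds for $\varphi^\infty$ on $\operatorname{spt}\gamma^\circ$ as well. In other words, for $|z|=1$,
$$\nabla\varphi_i^\circ(z)\in\partial\varphi_i^\infty(z),\qquad\sum_i\lambda_i\varphi_i^\infty(z)=\tfrac12 .$$
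Therefore the values of $\varphi_i^\infty-\varphi_i^\circ$ at two points $y,z$ of the sphere differ by $O(|y-z|^2)$. The sphere is connected, so $\varphi_i^\infty-\varphi_i^\circ$ equals a constant $b_i$ on it, and $\sum_i\lambda_ib_i=0$. Subtract these constants.

Every point of $B_1$ lies on a chord of the sphere orthogonal to $E_i$. Along this chord $\varphi_i^\circ$ is constant, so convexity gives $\varphi_i^\infty\le\varphi_i^\circ$ on it. At an endpoint $z$, the subgradient $\nabla\varphi_i^\circ(z)\in E_i$ is orthogonal to the chord, which gives the reverse inequality. ∎

**Proof of (a).** Use family 1 if $d=2$. Otherwise use family 2 with a one-dimensional first block. In both cases $\dim E_1=d-1$. It suffices to prove the conclusions for large $n$ along every subsequence as in Lemma 5.1.

By (5.2), $\sum_i\lambda_i\varphi_i^n<\frac12|z|^2$ on $B_{1/2}$ for large $n$. By (5.3), every barycenter gives zero mass to $B_{1/2}$.

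Let $D=\partial\varphi_1^n(B_{1/2})$. On $B_{1/2}$ the subgradients of $\varphi_1^n$ converge uniformly to $\nabla\varphi_1^\circ$, so $D\subset B_R$ for large $n$.

On $E_1\cap\overline B_{1/2}$, the function $\varphi_1^\circ$ has a strict minimum at $0$. Hence, for large $n$ and all small $y\in E_1$, the function $\varphi_1^n(z)-y\cdot z$ attains its minimum over this disc in the relative interior. At the minimum point, $\varphi_1^n$ has a subgradient $x$ with $P_1x=y$. So $P_1(D)$ contains a $(d-1)$-dimensional disc, and $\mathcal H^{d-1}(D)>0$.

Now assume that $\mu_1^n$ has a density that is positive on $B_R$. Let $S$ be a representative of its Brenier map to the barycenter. Let $x\in\partial\varphi_1^n(z)$ with $z\in B_{1/2}$. For a.e. $y\in B_R$ we have $y\in\partial\varphi_1^n(S(y))$ and $|S(y)|\ge\frac12$. By monotonicity,
$$(S(y)-z)\cdot(y-x)\ge0\quad\text{for a.e. }y\in B_R.$$
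Suppose that $S$ is continuous at $x$. Letting $y\to x$ from every direction gives both $S(x)=z$ and $|S(x)|\ge\frac12$, a contradiction. ∎

**Proof of (b).** Use family 2 with all blocks of dimension at least $3$, or family 3 with $d\ge4$. Fix $i$, and let $m\ge3$ be the codimension of $E_i$. The measure $(P_i)_\#\sigma$ has density proportional to $(1-|y|^2)^{(m-2)/2}$ on the unit ball of $E_i$.

The odd map $\Theta=(\lambda_i/a_i)\nabla\varphi_i^\circ|_{E_i}$ tends to the identity in $C^\infty_{\rm loc}$ as $\varepsilon\to0$. Up to a dilation, $\mu_i^\circ$ therefore has density on $E_i$ proportional to $h_+^{(m-2)/2}$, where
$$h=\Big[(1-|y|^2)(\det D\Theta)^{-2/(m-2)}\Big]\circ\Theta^{-1}\quad\text{on }E_i\cap\overline B_{3/2}.$$
As $\varepsilon\to0$, the even function $h$ tends to $1-|x|^2$ in $C^2$. Fix $\varepsilon$ so small that $h$ is concave, for every $i$.

Since $0<\frac{m-2}{2m}<1$, the sets
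$$K_s=\Big\{x+y:\ x\in E_i\cap\overline B_{3/2},\ h(x)\ge0,\ y\in E_i^\perp,\ |y|\le s\,h(x)^{\frac{m-2}{2m}}\Big\}$$
are centrally symmetric convex bodies. The uniform measure on $K_s$ has $E_i$-marginal proportional to $h_+^{(m-2)/2}$. After the same dilation, it therefore converges in $W_2$ to $\mu_i^\circ$ as $s\to0$.

Approximate these bodies by smooth, uniformly convex, symmetric ones. Lemma 5.1 and (5.2) then give $\nu(B_{1/2})=0$, as in (a).

By uniqueness, $\nu$ is centrally symmetric, and each Brenier map $S_i$ from $\mu_i$ to $\nu$ is odd almost everywhere. Since $|S_i|\ge\frac12$ almost everywhere, no representative of $S_i$ is continuous at $0$. ∎

## References

[AC] M. Agueh, G. Carlier, *Barycenters in the Wasserstein space*, SIAM J. Math. Anal. 43 (2011).

[BF] C. Brizzi, G. Friesecke, *The dimension of optimal plans in multi-marginal optimal transport*, arXiv:2611.29080.

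[BFR] C. Brizzi, G. Friesecke, T. Ried, *p-Wasserstein barycenters*, arXiv:2405.09381.

[BP] C. Brizzi, L. Portinale, *On the q-integrability of p-Wasserstein barycenters*, arXiv:2602.18293.

[Ca] L. Caffarelli, *The regularity of mappings with a convex potential*, J. Amer. Math. Soc. 5 (1992).

[CE] G. Carlier, I. Ekeland, *Matching for teams*, Econom. Theory 42 (2010).

[CEK] G. Carlier, K. Eichinger, A. Kroshnin, *Entropic-Wasserstein barycenters: PDE characterization, regularity and CLT*, arXiv:2012.10701.

[CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).

[DF] G. De Philippis, A. Figalli, *Partial regularity for optimal transport maps*, Publ. Math. IHÉS 121 (2015).

[Ev] L. C. Evans, *Quasiconvexity and partial regularity in the calculus of variations*, Arch. Rational Mech. Anal. 95 (1986).

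[FK] A. Figalli, Y.-H. Kim, *Partial regularity of Brenier solutions of the Monge–Ampère equation*, Discrete Contin. Dyn. Syst. 28 (2010).

[FR] G. Friesecke, T. Ried, *Partial regularity of optimal transport with Coulomb cost*, arXiv:2508.01756.

[GK] M. Goldman, L. Koch, *Partial regularity for optimal transport with p-cost away from fixed points*, arXiv:2407.08846.

[GM] M. Giaquinta, L. Martinazzi, *An Introduction to the Regularity Theory for Elliptic Systems, Harmonic Maps and Minimal Graphs*, 2nd ed., Edizioni della Normale, 2012.

[GO] M. Goldman, F. Otto, *A variational proof of partial regularity for optimal transportation maps*, arXiv:1704.05339.

[GS] W. Gangbo, A. Święch, *Optimal maps for the multidimensional Monge–Kantorovich problem*, Comm. Pure Appl. Math. 51 (1998).

[Ke] H. G. Kellerer, *Duality theorems for marginal problems*, Z. Wahrsch. Verw. Gebiete 67 (1984).

[KP1] Y.-H. Kim, B. Pass, *A general condition for Monge solutions in the multi-marginal optimal transport problem*, SIAM J. Math. Anal. 46 (2014).

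[KP2] Y.-H. Kim, B. Pass, *Wasserstein barycenters over Riemannian manifolds*, Adv. Math. 307 (2017).

[Li] T. Lim, *Maximal monotonicity and cyclic involutivity of multiconjugate convex functions*, SIAM J. Optim. 33 (2023).

[Lo] G. Loeper, *On the regularity of solutions of optimal transportation problems*, Acta Math. 202 (2009).

[OPR] F. Otto, M. Prod'homme, T. Ried, *Variational approach to regularity of optimal transport maps: general cost functions*, arXiv:2007.11549.

[Pa] B. Pass, *Multi-marginal optimal transport: theory and applications*, ESAIM Math. Model. Numer. Anal. 49 (2015).
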